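\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\J}{\mathcal{J}}

\begin{document}

\title[Rough operators in Banach spaces]{Rough singular integrals and Radon transforms in Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a rough homogeneous singular integral with kernel in $L\log L$ is of weak type $(1,1)$ for functions with values in an arbitrary UMD space. The same holds for compositions of such operators with kernels in $L^r$, $r>1$. We also prove that singular integrals along polynomial curves and surfaces are bounded on $L^p$ with values in an arbitrary UMD space. Earlier results of this kind required the space to be an interpolation space between a Hilbert space and a UMD space. The proofs rest on a smoothing estimate for directional averages that holds in every Banach space of nontrivial type. This estimate also gives, for all such spaces, the H\"older inequality for circular means on the sphere to which Lafforgue's strong Banach property (T) for ${\rm SL}_3(\R)$ has been reduced.
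\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is the action of rough singular integrals, and of their compositions, on functions with values in a Banach space. Let $d\ge2$, and let $\Omega$ be homogeneous of degree zero, integrable on $S^{d-1}$ and of mean value zero. Put
\begin{equation}\label{eq:T}
T_\Omega f(x)={\rm p.\,v.}\int_{\R^d}\frac{\Omega(y)}{|y|^d}f(x-y)\,dy .
\end{equation}
For $\Omega\in L\log L(S^{d-1})$, Calder\'on and Zygmund \cite{CZ1} proved that $T_\Omega$ is bounded on $L^p$, $1<p<\infty$. Seeger \cite{Se}, following work in low dimensions such as \cite{CR}, proved that it is of weak type $(1,1)$. The corresponding problem for maximal truncations was solved recently by Lai \cite{Lai2}. Hu, Lai and Xue \cite{HLX} obtained weighted bounds and a weak type $L\log L$ estimate for $T_{\Omega_1}T_{\Omega_2}$, and asked whether the latter is optimal.

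Smooth singular integrals have a complete vector-valued theory, whose natural setting is the class of UMD spaces (see \cite{Bo2,HNVW}). The situation for rough kernels has been different. Three observations motivate our work.
\begin{enumerate}[\quad (i).]
\item Seeger's theorem, the weighted theory of \cite{DR}, and the theory of singular integrals along curves \cite{SW} all obtain a power gain from Plancherel's theorem. That theorem is available only in Hilbert spaces.
\item The gain survives in a complex interpolation space $[H,Y]_\theta$, where $H$ is a Hilbert space and $Y$ is UMD. For such spaces Lai \cite{Lai1} proved the weak type $(1,1)$ of $T_\Omega$, and Hyt\"onen \cite{Hy} and Hong and Liu \cite{HL} treated Hilbert transforms along curves. Whether every UMD space has this form is a question of Rubio de Francia \cite{Ru}.
\item The same difficulty occurs in Lafforgue's work on strong property (T) \cite{La1,La2}, where a power gain is needed for circular means of vector-valued functions on $S^2$.
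\end{enumerate}

We show that the gain is present in every Banach space of nontrivial type, with no interpolation hypothesis. The results are the following.

\begin{theorem}\label{thm1}
Let $X$ be a UMD space, and let all kernels below have mean value zero.
\begin{enumerate}[\rm (i)]
\item If $\Omega\in L\log L(S^{d-1})$, then for all $\lambda>0$,
$$|\{x\in\R^d:\,\|T_\Omega f(x)\|_X>\lambda\}|\lesssim\frac1\lambda\int_{\R^d}\|f(x)\|_X\,dx .$$
\item If $\Omega_1,\dots,\Omega_m\in L^r(S^{d-1})$ for some $r>1$, then the same inequality holds for $T_{\Omega_1}\cdots T_{\Omega_m}$.
\item If $\Omega\in L^\infty(S^{d-1})$, $1<p<\infty$ and $w\in A_p(\R^d)$, then $T_\Omega$ is bounded on $L^p(\R^d,w;X)$.
\end{enumerate}
\end{theorem}

\begin{remark}
The UMD property is necessary, already for the Riesz transforms. Part (ii) shows that the unweighted $L\log L$ estimate in \cite{HLX} is not optimal. It is stated there, with a reference to \cite{PS}, that weak type $(1,1)$ fails for compositions. However, the obstruction in \cite{PS} concerns operators with two different homogeneities. For $X=\mathbb C$, part (ii) is only a combination of \cite{CZ2} and \cite{Se}.
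\end{remark}

\begin{theorem}\label{thm2}
Let $X$ be a UMD space, $1<p<\infty$ and $d\ge1$. Let $\Omega\in L^r(S^{d-1})$, $r>1$, have mean value zero, and let $\mathcal P:\R^d\to\R^{d'}$ be a polynomial map. Then
$$\Big\|\int_{a<|y|<b}\frac{\Omega(y)}{|y|^d}f(\cdot-\mathcal P(y))\,dy\Big\|_{L^p(\R^{d'};X)}\le C\|f\|_{L^p(\R^{d'};X)}$$
for $0<a<b<\infty$. The constant depends only on $X,p,d,\Omega$ and the degree of $\mathcal P$.
\end{theorem}

\begin{remark}
For $d=1$ and $\Omega(y)={\rm sgn}\,y$, this says that Hilbert transforms along polynomial curves are bounded with values in every UMD space. To our knowledge this is new even for the parabola $(y,y^2)$.
\end{remark}

The last theorem needs only nontrivial type. We write $\mathbb T=\R/\Z$.

\begin{theorem}\label{thm3}
Let $\pi$ be a strongly continuous isometric representation of a Lie group $G$ on a Banach space $Z$ of nontrivial type. Let $c_\delta(t)\in G$ depend smoothly on $(\delta,t)\in J\times\mathbb T$, where $J$ is a compact interval, and put $v_\delta(t)=c_\delta(t)^{-1}\partial_tc_\delta(t)$. Suppose that the vectors $\partial_t^kv_\delta(t)$, $k\ge0$, span the Lie algebra of $G$ for every $(\delta,t)$. Then there is $\sigma>0$ such that
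$$\Big\|\int_{\mathbb T}\pi(c_\delta(t))\,dt-\int_{\mathbb T}\pi(c_{\delta'}(t))\,dt\Big\|_{Z\to Z}\lesssim|\delta-\delta'|^\sigma,\qquad \delta,\delta'\in J .$$
\end{theorem}

For $f$ on $S^2$ and $|\delta|\le1$, let $\mathcal T_\delta f(x)$ be the mean of $f$ over the circle $\{y\in S^2:\,x\cdot y=\delta\}$.

\begin{corollary}\label{cor}
If $X$ has nontrivial type and $1<p<\infty$, then there is $\sigma>0$ such that
\begin{equation}\label{eq:laff}
\|\mathcal T_\delta-\mathcal T_0\|_{L^p(S^2;X)\to L^p(S^2;X)}\lesssim|\delta|^\sigma .
\end{equation}
\end{corollary}

\begin{remark}
Lafforgue \cite{La1} proved \eqref{eq:laff} for Hilbert spaces and deduced strong property (T) for ${\rm SL}_3(\R)$. In \cite{La2} he proved the non-archimedean analogue for all spaces of nontrivial type, and the real case remained open. Partial results are in \cite{Pi,dS1}; we know of no earlier proof in general. Nontrivial type is necessary: in its absence the left side of \eqref{eq:laff} is the regular norm, which equals $2$ for $\delta\ne0$.

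De la Salle \cite{dS1} showed that \eqref{eq:laff} with $p=2$ is the only geometric input needed for strong Banach property (T) of ${\rm SL}_3(\R)$. By that reduction, Corollary \ref{cor} gives this property for spaces of nontrivial type. We prove only the inequalities here, and refer to \cite{dS1,LS1,dS2} for the reductions for higher rank groups and lattices.
\end{remark}

The common source of these results is Theorem \ref{thm:core}. Bourgain's Hausdorff--Young inequality \cite{Bo1} gives a weak form of orthogonality for parallel frequency strips, whereas averages in different directions lead to strips that are not parallel. We first restrict the frequency to a small ball, on which neighbouring strips are parallel up to an admissible error. We can then apply Bourgain's inequality many times, while paying for the restriction only once.

This iteration is a real-variable counterpart of the fast Fourier transform argument in \cite{La2}, and it resembles the induction on scales in \cite{PrS}. Related averaging estimates on the Heisenberg group, for uniformly convex spaces, are due to Oppenheim \cite{Op} and to de Laat and de la Salle \cite{LS2}. Once Theorem \ref{thm:core} is available, we follow the decompositions of \cite{Se} and \cite{DR} and the transference method of \cite{CW}.

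The paper is arranged as follows. Section 2 contains notation and known lemmas. In Section 3 we prove the smoothing estimate. In Section 4 we use it to decompose rough operators in UMD spaces. The theorems are proved in Section 5.

\section{Preliminary}
All Banach spaces are complex, and $\|f\|_p$ is the norm in $L^p(\R^n;X)$. We write $A\lesssim B$ if $A\le CB$, with $C$ independent of the functions and scales involved. The letters $\sigma$ and $\epsilon$ denote positive exponents, which may decrease from line to line. Identities between Fourier multipliers are applied to functions with finite-dimensional range, where they reduce to scalar identities.

Let $\varepsilon_m$ be independent random signs. A space has \emph{nontrivial type} if $\mathbb E\|\sum\varepsilon_mx_m\|\lesssim(\sum\|x_m\|^r)^{1/r}$ for some $r>1$. It is \emph{UMD} if the Hilbert transform is bounded on $L^2(\R;X)$. Both properties pass from $X$ to $L^p(X)$ for $1<p<\infty$. A UMD space has nontrivial type, and its dual is UMD. See \cite{HNVW} for these facts.

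We use $\widehat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}dx$, and call ${\rm supp}\,\widehat f$ the spectrum of $f$. For $\phi\in\mathcal S(\R)$ and $v\in\R^n$, let
$$A^\phi_vf(x)=\int_\R\phi(s)f(x-sv)\,ds=\widehat\phi(v\cdot D)f(x).$$
Fix an even real function $\chi\in C_c^\infty(-2,2)$ with $\chi=1$ on $[-1,1]$. The operators $\chi(v\cdot D-\tau)$, $v\in\R^n$, $\tau\in\R$, are convolutions with measures of uniformly bounded variation. Fix also a smooth radial real function $\beta$, supported in $\{1/2\le|\xi|\le2\}$, with $\sum_m\beta(2^{-m}\xi)=1$ for $\xi\ne0$. Put $P_m=\beta(2^{-m}D)$.

\begin{lemma}[see \cite{Bo1} and Chapter 13 of \cite{HNVW}]\label{lem:HY}
If $Z$ has nontrivial type, then there is $q\in[2,\infty)$ such that $\|\widehat F\|_{L^q(\R;Z)}\lesssim\|F\|_{L^{q'}(\R;Z)}$.
\end{lemma}

Let $X$ have nontrivial type and $1<p<\infty$. Apply the lemma with $Z=L^p(\R^n;X)$ and $F(s)=\check\chi(s)f(\cdot+sv/b)$. This gives
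\begin{equation}\label{eq:strips}
\int_\R\Big\|\chi\Big(\frac{v\cdot D-\tau}{b}\Big)f\Big\|_p^q\,d\tau\lesssim b\,\|f\|_p^q,\qquad v\in\R^n,\ b>0 .
\end{equation}

Given positive integers $a_1,\dots,a_n$, put $\Lambda_m\xi=(2^{ma_1}\xi_1,\dots,2^{ma_n}\xi_n)$. For a finite measure $k$, define $k_m$ by $\widehat{k_m}(\xi)=\widehat k(\Lambda_{-m}\xi)$. Fix $\varphi$ with $\widehat\varphi\in C_c^\infty(\R^n\setminus\{0\})$ and $\sum_m\widehat{\varphi_m}=1$ off the origin. When all $a_i=1$ we take $\widehat\varphi=\beta$. Sums over $m$ in the next two lemmas are finite.

\begin{lemma}[see \cite{Hy}]\label{lem:LP}
Let $X$ be UMD, $1<p<\infty$, and $\widehat\zeta\in C_c^\infty(\R^n\setminus\{0\})$. Then
$$\mathbb E\Big\|\sum_m\varepsilon_m\zeta_m*f\Big\|_p^p\lesssim\|f\|_p^p,\qquad
\Big\|\sum_m\zeta_m*g_m\Big\|_p^p\lesssim\mathbb E\Big\|\sum_m\varepsilon_mg_m\Big\|_p^p .$$
\end{lemma}

The first inequality is a case of the anisotropic Mihlin theorem, and the second follows by duality.

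\begin{lemma}[see \cite{Bo2,GW}]\label{lem:shift}
Let $X$ be UMD, $1<p<\infty$, and let $\mathcal K\subset\R^n$ be compact. If $z_m$ has spectrum in $\Lambda_m\mathcal K$, then for $u\in\R^n$,
$$\mathbb E\Big\|\sum_m\varepsilon_mz_m(\cdot-\Lambda_{-m}u)\Big\|_p^p\lesssim\log^{np}(2+|u|)\,\mathbb E\Big\|\sum_m\varepsilon_mz_m\Big\|_p^p .$$
\end{lemma}

For $n=1$ this is Bourgain's translation lemma. The general case follows by applying it in each coordinate, with values in the UMD space $L^p(\R^{n-1};X)$.

\begin{lemma}[see \cite{CZ1,CZ2}]\label{lem:CZ}
{\rm (i)} If $\Omega\in L\log L(S^{d-1})$ has mean value zero, then $T_\Omega=T_{\Omega'_0}+\sum_{j=1}^dR_jT_{\Omega'_j}$, where the $R_j$ are the Riesz transforms and the $\Omega'_j$ are odd and integrable.

{\rm (ii)} For $1<r<\infty$, the operators $aI+T_\Omega$, with $a\in\mathbb C$ and $\Omega\in L^r(S^{d-1})$ of mean value zero, form an algebra.
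\end{lemma}

An operator with an odd integrable kernel is an average of directional Hilbert transforms. Hence the operator in (i) is bounded on $L^2(\R^d;X)$ whenever $X$ is UMD.

\section{Smoothing estimates for directional averages}
Throughout this section $X$ has nontrivial type, $1<p<\infty$, and $q$ is the exponent in \eqref{eq:strips}. We start with the case in which the direction moves transversally to the frequency strips.

\begin{lemma}\label{lem:step}
There is an integer $K=K(q,n)$ with the following property. Let $J$ be a compact interval and $w\in C^2(J;\R^n)$, with $|w'|,|w''|\le C_0$ for some $C_0\ge1$. If $0<\eta\le1$ and $f$ has spectrum in $\{|\xi|\le2\}$, then
$$\int_J\Big\|\chi\Big(\frac{w(t)\cdot D}{\eta^{2K}}\Big)(1-\chi)\Big(\frac{w'(t)\cdot D}{\eta}\Big)f\Big\|_p\,dt\lesssim\eta\,\|f\|_p .$$
The constant depends only on $X,p,n,C_0$ and $|J|$.
\end{lemma}

\begin{proof}
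We may assume that $\eta$ is small. Put $\rho=\eta^2$. By a smooth partition of unity in frequency, $f$ is a sum of $O(\rho^{-n})$ functions $f_\omega$. Here $|\omega|\le3$, the spectrum of $f_\omega$ lies in the ball $B(\omega,\rho)$, and $\|f_\omega\|_p\lesssim\|f\|_p$. Divide $J$ into intervals $I$ of length between $\rho/2$ and $\rho$.

Fix $\omega$ and $I$. If $(1-\chi)(w'(t)\cdot D/\eta)f_\omega$ vanishes for all $t\in I$, this pair contributes nothing. Otherwise $|w'(t)\cdot\xi|\ge\eta$ for some $t\in I$ and some $\xi\in B(\omega,\rho)$. Since $\rho=\eta^2$, it follows that
\begin{equation}\label{eq:trans}
|w'(t)\cdot\omega|\ge\eta/2\qquad\text{for all }t\in I .
\end{equation}
Put $N_b(t)=\|\chi(w(t)\cdot D/b)f_\omega\|_p$. We claim that
\begin{equation}\label{eq:iter}
\int_IN_{\rho b}(t)^q\,dt\lesssim\eta\int_IN_b(t)^q\,dt,\qquad 0<b\le\rho .
\end{equation}

Divide $I$ into intervals $I'$ of length between $b/(16C_0)$ and $b/(8C_0)$. Let $t,t_0\in I'$ and $\kappa=w'(t_0)\cdot\omega$. For $\xi\in B(\omega,\rho)$, Taylor's formula gives
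$$|w(t)\cdot\xi-w(t_0)\cdot\xi-(t-t_0)\kappa|\le C_0|t-t_0|\rho+2C_0|t-t_0|^2\le\rho b .$$
If in addition $|w(t)\cdot\xi|\le2\rho b$, then
$$|w(t_0)\cdot\xi+(t-t_0)\kappa|\le3\rho b,\qquad |w(t_0)\cdot\xi|\le2\rho b+4C_0|t-t_0|\le b .$$
We may therefore insert the two corresponding cutoffs without changing $\chi(w(t)\cdot D/(\rho b))f_\omega$. Thus
$$N_{\rho b}(t)\lesssim\Big\|\chi\Big(\frac{w(t_0)\cdot D+(t-t_0)\kappa}{3\rho b}\Big)\,\chi\Big(\frac{w(t_0)\cdot D}{b}\Big)f_\omega\Big\|_p .$$
For fixed $t_0$, the strips in the first factor are parallel. So \eqref{eq:strips} and \eqref{eq:trans} give
$$\int_{I'}N_{\rho b}(t)^q\,dt\lesssim\frac{\rho b}{|\kappa|}N_b(t_0)^q\lesssim\eta\,|I'|\,N_b(t_0)^q .$$
Averaging over $t_0\in I'$ and summing over $I'$ proves \eqref{eq:iter}.

Apply \eqref{eq:iter} with $b=\rho,\rho^2,\dots,\rho^{K-1}$, and use $N_\rho\lesssim\|f\|_p$. By H\"older's inequality,
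$$\int_IN_{\rho^K}(t)\,dt\lesssim_K\eta^{(K-1)/q}\,|I|\,\|f\|_p .$$
Summing over $I$ and $\omega$ gives the bound $\eta^{(K-1)/q-2n}\|f\|_p$. It suffices to take $K\ge1+(2n+1)q$.
\end{proof}

Let $Q\subset\R^k$ be a closed cube. A smooth map $v:Q\to\R^n$ is of \emph{finite type} if there are $N\ge1$ and $c_0>0$ such that
\begin{equation}\label{eq:ft}
\max_{|\alpha|\le N}|\partial^\alpha v(t)\cdot\xi|\ge c_0|\xi|,\qquad t\in Q,\ \xi\in\R^n .
\end{equation}
By compactness, this holds if the derivatives of $v$, including $v$ itself, span $\R^n$ at every point. We write $\zeta^{(h)}=h^{-n}\zeta(\cdot/h)$.

\begin{theorem}\label{thm:core}
Let $v$ satisfy \eqref{eq:ft}. Let $\phi\in\mathcal S(\R)$, and let $\zeta\in\mathcal S(\R^n)$ have integral zero. There is $\sigma>0$ such that for $1\le r<\infty$ and $\ell,h>0$,
$$\int_Q\big\|A^\phi_{\ell v(t)}(\zeta^{(h)}*f)\big\|_p^r\,dt\lesssim\Big(\frac h\ell\Big)^\sigma\|f\|_p^r .$$
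The constants depend on $v$ only through $N$, $c_0$ and $\|v\|_{C^{N+1}}$.
\end{theorem}

\begin{proof}
The norm under the integral is at most $C\|f\|_p$, so we may take $r=1$. By dilation we may take $h=1$ and $\ell=M$, with $M$ large.

Suppose first that $f$ has spectrum in $\{1/2\le|\xi|\le2\}$. Put $\eta_j=M^{-(2K)^{-j}}$, so that $\eta_{j-1}=\eta_j^{2K}$, and let
$$U_\alpha=\chi\big(\partial^\alpha v(t)\cdot D/\eta_{|\alpha|}\big),\qquad|\alpha|\le N .$$
For large $M$, \eqref{eq:ft} shows that the product of all the $U_\alpha$ annihilates $f$. List the multi-indices as $\alpha_0=0,\alpha_1,\alpha_2,\dots$, in order of nondecreasing length. Telescoping gives
$$U_0f=\sum_{i\ge1}U_{\alpha_0}\cdots U_{\alpha_{i-1}}(1-U_{\alpha_i})f .$$
For $i\ge1$ write $\alpha_i=\alpha'+e_l$. The multi-index $\alpha'$ occurs earlier in the list, so the $i$-th term has norm at most $C\|U_{\alpha'}(1-U_{\alpha_i})f\|_p$. Apply Lemma \ref{lem:step} in the variable $t_l$, with $w=\partial^{\alpha'}v$ and $\eta=\eta_{|\alpha_i|}$. We obtain
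$$\int_Q\|\chi(Mv(t)\cdot D)f\|_p\,dt\lesssim\eta_N\|f\|_p .$$

Next, $\|\phi-\phi*\check\chi^{(b)}\|_1\lesssim b$. Taking $b=M^{-1/2}$, we see that $A^\phi_{Mv}$ differs from $A^\phi_{Mv}\chi(M^{1/2}v\cdot D)$ by an operator of norm $O(M^{-1/2})$. Hence, for some $\sigma\in(0,1)$,
$$\int_Q\|A^\phi_{Mv(t)}f\|_p\,dt\lesssim M^{-\sigma}\|f\|_p .$$
This holds for all $M>0$, being trivial when $M$ is bounded.

For general $f$, write $\zeta=\sum_mP_m\zeta$. Since $\zeta$ has integral zero, $\|P_m\zeta\|_1\lesssim2^{-|m|}$. Rescaling the last estimate for each $m$ gives the bound $\sum_m2^{-|m|}(2^mM)^{-\sigma}\|f\|_p\lesssim M^{-\sigma}\|f\|_p$.
\end{proof}

\section{Decomposition of the rough operators}
In this section $X$ is UMD. The first lemma passes from one frequency scale to all of them at a logarithmic cost.

\begin{lemma}\label{lem:sum}
Let $1<p<\infty$, and let $k^\theta\in L^1(\R^n)$ be a measurable family over a finite measure space, with ${\rm supp}\,\widehat{k^\theta}\subset{\rm supp}\,\widehat\varphi$. Suppose that for some $A>0$ and $R\ge2$, and for all $f$ and $\theta$,
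$$\int\|k^\theta*f\|_p^p\,d\theta\le A^p\|f\|_p^p,\qquad\int_{|u|>R}|k^\theta(u)|\log^n(2+|u|)\,du\le A .$$
Then for every finite set $\J\subset\Z$,
$$\int\Big\|\sum_{m\in\J}k^\theta_m*f\Big\|_p^p\,d\theta\lesssim(A\log^{2n}R)^p\|f\|_p^p .$$
\end{lemma}

\begin{proof}
Choose $\widehat\zeta\in C_c^\infty(\R^n\setminus\{0\})$ equal to $1$ on ${\rm supp}\,\widehat\varphi$. Let $Z$ be the subspace of $L^p(\{\pm1\}^{\J}\times\R^n;X)$ formed by the sums $\sum\varepsilon_mz_m$ in which $z_m$ has spectrum in $\Lambda_m({\rm supp}\,\widehat\zeta)$. Define a representation of $\R^n$ on $Z$ by
$$\pi(u)\sum_m\varepsilon_mz_m=\sum_m\varepsilon_mz_m(\cdot-\Lambda_{-m}u).$$
By Lemma \ref{lem:shift}, $\|\pi(u)\|\lesssim\log^n(2+|u|)$.

Take $z=\sum\varepsilon_m\zeta_m*f$, and put $\pi(k^\theta)z=\int k^\theta(u)\pi(u)z\,du$. Since $k_m^\theta=\zeta_m*k_m^\theta*\zeta_m$, Lemma \ref{lem:LP} gives
$$\|z\|_Z\lesssim\|f\|_p,\qquad\Big\|\sum_{m\in\J}k_m^\theta*f\Big\|_p\lesssim\|\pi(k^\theta)z\|_Z .$$
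Let $F(u)=\pi(-u)z$ for $|u|\le2R$, and $F(u)=0$ otherwise. For $|u|\le R$,
$$\pi(k^\theta)z=\pi(u)\big[(k^\theta*F)(u)\big]+\int_{|u-u'|>2R}k^\theta(u')\pi(u')z\,du' .$$
In the last integral $|u'|>R$. Therefore
$$\|\pi(k^\theta)z\|_Z\lesssim(\log^nR)\,\|(k^\theta*F)(u)\|_Z+A\|z\|_Z .$$
Raise this to the power $p$, average over $|u|\le R$, and integrate in $\theta$. By Fubini's theorem the first hypothesis also holds for $Z$-valued functions. Since $\|F(u)\|_Z\lesssim(\log^nR)\|z\|_Z$, the lemma follows.
\end{proof}

For $M\ge1$ and $\theta\in S^{d-1}$, define the conical cutoff
$$\Gamma_\theta=\sum_{m\in\Z}P_m\,\chi(2^{-m-2}M\theta\cdot D).$$

\begin{lemma}\label{lem:cone}
There is $\sigma>0$ such that
$$\Big\|\int_{S^{d-1}}\Gamma_\theta g_\theta\,d\theta\Big\|_2\lesssim M^{-\sigma}\Big(\int_{S^{d-1}}\|g_\theta\|_2^2\,d\theta\Big)^{1/2}.$$
\end{lemma}

\begin{proof}
The symbol of $\Gamma_\theta$ is even. By duality it suffices to show that $\int\|\Gamma_\theta f\|_2^2\,d\theta\lesssim M^{-2\sigma}\|f\|_2^2$ for $X^*$-valued $f$. Use isotropic dilations and $k^\theta=\chi(M\theta\cdot D/4)\varphi$. The sphere is covered by finitely many charts $v:Q\to S^{d-1}$, each of finite type with $N=1$. So Theorem \ref{thm:core} gives the first hypothesis of Lemma \ref{lem:sum} with $A=CM^{-\sigma}$, where we may take $\sigma\le1$. The second hypothesis holds with $R=2M^2$, because $\check\chi$ and $\varphi$ decay rapidly. Apply that lemma, decrease $\sigma$ to absorb the logarithm, and let $\J$ increase to $\Z$.
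\end{proof}

Fix $\psi\in C_c^\infty(1/2,2)$ with $\sum_j\psi(2^{-j}t)=1$ for $t>0$, and put
$$K_j(y)=\psi(2^{-j}|y|)\,\Omega(y)|y|^{-d}.$$
The next result is Seeger's decomposition \cite{Se}, with Lemma \ref{lem:cone} in place of Plancherel's theorem. It uses no cancellation of $\Omega$.

\begin{theorem}\label{thm:bad}
Let $\{Q\}$ be a finite family of disjoint dyadic cubes. Let $b_Q$ be bounded $X$-valued functions with finite-dimensional range, supported in $Q$, with $\int b_Q=0$ and $\|b_Q\|_1\lesssim|Q|$. Put $B_j=\sum_{\ell(Q)=2^j}b_Q$ and $\mathcal B=\sum_Q\|b_Q\|_1$. There is $\epsilon>0$ such that, if $\|\Omega\|_\infty\le1$ and $s\ge1$, then
$$\sum_jK_j*B_{j-s}=G_s+E_s,\qquad\|G_s\|_2\lesssim2^{-\epsilon s}\mathcal B^{1/2},\quad\|E_s\|_1\lesssim2^{-\epsilon s}\mathcal B .$$
\end{theorem}

\begin{proof}
Let $M=2^{s/(2d+4)}$. Partition $S^{d-1}$ into sets $I$ of diameter at most $1/M$ and of measure $|I|\approx M^{1-d}$. Let $K_{j,I}$ be the restriction of $K_j$ to the cone over $I$, and put
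$$g_I=\sum_jK_{j,I}*B_{j-s},\qquad G_s=\sum_I\frac1{|I|}\int_I\Gamma_{\theta'}g_I\,d\theta',\qquad E_s=\sum_Ig_I-G_s .$$

We first estimate $G_s$. Fix $I$. Let $\mathcal R_j$ be the rectangle centered at the origin with half-length $2^{j+1}$ along a fixed vector of $I$, and half-width $2^{j+1}/M$ in the orthogonal directions. Let $r_j=|\mathcal R_j|^{-1}\mathbf 1_{\mathcal R_j}$ and $h_j=\|B_{j-s}(\cdot)\|_X$. Then $|K_{j,I}|\lesssim|I|\,r_j$, and $r_j*r_i\le|\mathcal R_j|^{-1}\mathbf 1_{2\mathcal R_j}$ for $i\le j$. Hence
$$\|g_I\|_2^2\lesssim|I|^2\sum_j\int h_j(x)\Big(\frac1{|\mathcal R_j|}\int_{x+2\mathcal R_j}\sum_{i\le j}h_i\Big)dx\lesssim|I|^2\mathcal B .$$
For the last step, the cubes occurring in $\sum_{i\le j}h_i$ are disjoint and have side at most $2^{j-s}\le2^j/M$. Those that meet $x+2\mathcal R_j$ lie in $x+C\mathcal R_j$, and $\|b_Q\|_1\lesssim|Q|$. Now apply Lemma \ref{lem:cone}, with $g_\theta=g_I/|I|$ for $\theta\in I$. It gives $\|G_s\|_2\lesssim M^{-\sigma}\mathcal B^{1/2}$.

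We turn to $E_s$. With $\phi(t)=\psi(t)/t$ we have $K_{j,I}*B=\int_I\Omega(\theta)A^\phi_{2^j\theta}B\,d\theta$. It is therefore enough to prove that
\begin{equation}\label{eq:err}
\|(1-\Gamma_{\theta'})A^\phi_{2^j\theta}B_{j-s}\|_1\lesssim2^{-s/4}\|B_{j-s}\|_1\qquad\text{if }|\theta-\theta'|\le1/M .
\end{equation}
By dyadic dilation we may take $j=0$. Write $(1-\Gamma_{\theta'})A^\phi_\theta=\sum_mV_m$, where
$$V_m=P_m\,(1-\chi)(2^{-m-2}M\theta'\cdot D)\,A^\phi_\theta .$$
The cancellation of the $b_Q$ gives $\|V_mB_{-s}\|_1\lesssim\|P_mB_{-s}\|_1\lesssim2^{m-s}\|B_{-s}\|_1$. On the other hand, the symbol of $V_m$ is $2^{-m}a(2^{-m}\xi)\,\widehat{\phi'}(\theta\cdot\xi)$, with
$$a(\xi)=\frac{\beta(\xi)\,(1-\chi)(M\theta'\cdot\xi/4)}{2\pi i\,\theta\cdot\xi}.$$
On the support of $a$ we have $|\theta\cdot\xi|\ge2/M$. Thus $|\partial^\alpha a|\lesssim M^{1+|\alpha|}$ and $\|\check a\|_1\lesssim M^{d+2}=2^{s/2}$. It follows that $V_m$ has norm $O(2^{s/2-m})$ on $L^1(\R^d;X)$. Since $\sum_m\min\{2^{m-s},2^{s/2-m}\}\lesssim2^{-s/4}$, we obtain \eqref{eq:err}.
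\end{proof}

We now consider polynomial surfaces, allowing $d\ge1$. Fix $N\ge1$ and let
$$\gamma(y)=(y^\alpha)_{1\le|\alpha|\le N}\in\R^n,\qquad y\in\R^d .$$
Use the dilations with exponents $a_\alpha=|\alpha|$, so that $\gamma(2^jy)=\Lambda_j\gamma(y)$. Let $\mu$ be the image of the measure $K_0(y)\,dy$ under $\gamma$. The image of $K_j(y)\,dy$ is then $\mu_{-j}$.

\begin{theorem}\label{thm:pieces}
Let $1<p<\infty$, and let $\Omega\in L^r(S^{d-1})$, $r>1$, have mean value zero. There is $\epsilon>0$ such that the operators
$$T^sf=\sum_{j\in\J}\mu_j*\varphi_{j+s}*f,\qquad s\in\Z,$$
satisfy $\|T^sf\|_p\lesssim2^{-\epsilon|s|}\|f\|_p$, uniformly over finite sets $\J\subset\Z$.
\end{theorem}

\begin{proof}
We first show that
\begin{equation}\label{eq:single}
\|\mu*P_mf\|_p\lesssim2^{-\sigma m}\|f\|_p .
\end{equation}
We may assume $m\ge0$. Let $g=P_mf$ and $\ell=2^{-2m/3}$. Take $\phi\in C_c^\infty(-1,1)$ with integral one, and put $v(y)=(|\alpha|y^\alpha)_\alpha$. The components of $v$ are linearly independent polynomials, so $v$ is of finite type on $[-2,2]^d$. For $|\tau|\le1$ and bounded $y$,
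$$\gamma(e^{\ell\tau}y)=\gamma(y)+\ell\tau v(y)+O(\ell^2).$$
The measure $\Omega(y)|y|^{-d}dy$ is dilation invariant, and $\|g(\cdot+u)-g\|_p\lesssim2^m|u|\,\|f\|_p$. Substitute $e^{\ell\tau}y$ for $y$ in the integral defining $\mu*g$, and average against $\phi(\tau)\,d\tau$. This gives
$$\|\mu*g\|_p\le\int|K_0(y)|\,\|A^\phi_{\ell v(y)}g\|_p\,dy+C(\ell+2^m\ell^2)\|f\|_p .$$
The last term is $O(2^{-m/3})\|f\|_p$. Since $K_0\in L^r$, H\"older's inequality and Theorem \ref{thm:core} with $h=2^{-m}$ prove \eqref{eq:single}.

Put $k=\mu_{-s}*\varphi$, so that $T^sf=\sum_{j\in\J}k_{j+s}*f$. We apply Lemma \ref{lem:sum} to this single kernel.

If $s\le0$, then $\mu_{-s}$ has integral zero and is supported in $\{|u|\lesssim2^s\}$. Hence $\int|k(u)|\log^n(2+|u|)\,du\lesssim2^s$, and we may take $A=C2^s$ and $R=2$.

If $s>0$, convolution with $k$ has the same norm as convolution with $\mu*\varphi_s$. The spectrum of $\varphi_s$ lies in $\{|\xi|\gtrsim2^s\}$, so \eqref{eq:single} bounds this norm by $C2^{-\sigma s}$. Also $\mu_{-s}$ is supported in $\{|u|\lesssim2^{Ns}\}$. We may therefore take $A=C2^{-\sigma s}$ and $R=C2^{(N+1)s}$.

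In both cases Lemma \ref{lem:sum} gives the assertion.
\end{proof}

\section{Proof of Theorems}

\begin{proof}[Proof of Theorem \ref{thm1}]
(i) By homogeneity and density we may take $\lambda=1$ and assume that $f$ is a compactly supported dyadic step function. Form the Calder\'on--Zygmund decomposition $f=g+\sum_Qb_Q$ at height one. Then
$$\|g\|_2^2\lesssim\|f\|_1,\qquad\sum_Q|Q|\le\|f\|_1,\qquad\mathcal B\lesssim\|f\|_1,$$
and the $b_Q$ satisfy the hypotheses of Theorem \ref{thm:bad}. The function $T_\Omega g$ is controlled by the $L^2$ bound that follows from Lemma \ref{lem:CZ}(i). Outside $\bigcup_Q5Q$, a set of measure $O(\|f\|_1)$, we have
$$T_\Omega\Big(\sum_Qb_Q\Big)=\sum_{s\ge1}\sum_jK_j*B_{j-s}.$$

In the $s$-th term, split $\Omega$ at the height $2^{\epsilon s/2}$, where $\epsilon$ is given by Theorem \ref{thm:bad}. The large parts have total $L^1$ norm at most
$$C\mathcal B\sum_{s\ge1}\int_{\{|\Omega|>2^{\epsilon s/2}\}}|\Omega|\,d\theta\lesssim\|f\|_1\int_{S^{d-1}}|\Omega|\log(e+|\Omega|)\,d\theta .$$
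By Theorem \ref{thm:bad}, the bounded parts add up to $G+E$, where
$$\|G\|_2\lesssim\sum_{s\ge1}2^{-\epsilon s/2}\|f\|_1^{1/2},\qquad\|E\|_1\lesssim\sum_{s\ge1}2^{-\epsilon s/2}\|f\|_1 .$$
Chebyshev's inequality completes the proof of (i).

(ii) We may assume $r<\infty$. By Lemma \ref{lem:CZ}(ii), the composition equals $aI+T_\Omega$ with $\Omega\in L^r\subset L\log L$. Now apply (i).

(iii) Take $N=1$ in Theorem \ref{thm:pieces}, so that $\mu=K_0$. For $s\ge0$,
$$|K_0*\varphi_s(x)|+2^{-s}|\nabla(K_0*\varphi_s)(x)|\lesssim(1+|x|)^{-d-2}.$$
For $s<0$, the functions $\mu_{-s}*\varphi$ are uniformly Schwartz. Summing over dilates, the kernel $k^s$ of $T^s$ satisfies $|k^s(x)|\lesssim|x|^{-d}$ and $|\nabla k^s(x)|\lesssim2^{|s|}|x|^{-d-1}$. So for each $\tau\in(0,1)$ it is a standard kernel with H\"older exponent $\tau$ and constant $O(2^{\tau|s|})$.

Choose $\eta>0$ with $w^{1+\eta}\in A_p$. The vector-valued weighted Calder\'on--Zygmund theorem \cite{RRT} bounds the norm of $T^s$ on $L^p(w^{1+\eta};X)$ by $C_\tau2^{\tau|s|}$. Interpolation with change of measure against Theorem \ref{thm:pieces} gives
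$$\|T^s\|_{L^p(w;X)\to L^p(w;X)}\lesssim_\tau2^{\tau|s|-\epsilon\eta|s|/(1+\eta)}.$$
For small $\tau$ this is summable in $s$, uniformly in $\J$. Let $\J$ increase to $\Z$ and apply Fatou's lemma to smooth compactly supported $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Summing Theorem \ref{thm:pieces} over $s$ shows that the convolutions with $\sum_{j\in\J}\mu_j$ are uniformly bounded on $L^p(\R^n;X)$. Let $\nu$ be the image under $\gamma$ of $\mathbf 1_{\{a<|y|<b\}}\Omega(y)|y|^{-d}dy$. It differs from such a sum by a measure of variation $O(\|\Omega\|_1)$. This proves the theorem for $\mathcal P=\gamma$.

If $\mathcal P$ has degree at most $N$, then $\mathcal P=\mathcal P(0)+L\gamma$ for a linear map $L$. Up to a translation, the operator in question is $\int\pi(u)\,d\nu(u)$, where $\pi(u)f=f(\cdot-Lu)$ acts isometrically on $Z=L^p(\R^{d'};X)$. By transference \cite{CW}, its norm is at most that of convolution with $\nu$ on $L^p(\R^n;Z)$. By Fubini's theorem, the latter is at most the norm on $L^p(\R^n;X)$.
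\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Identify the Lie algebra with $\R^n$, and put $S_\delta=\int_{\mathbb T}\pi(c_\delta(t))\,dt$. Take even smooth functions $\Phi$ on $\R^n$ and $\phi$ on $\R$, supported in the unit balls and of integral one. Put $\zeta=\Phi-\Phi^{(2)}$, and for small $h>0$ define
$$\Phi_h=\int\Phi(u)\pi(\exp hu)\,du,\qquad\Delta_h=\Phi_h-\Phi_{2h}=\int\zeta(u)\pi(\exp hu)\,du .$$
We use the following consequence of the change of variables formula. If $H$ is within a small distance $\tau$ of the identity in $C^1(B(0,3))$, then the images of $\zeta\,du$ and $\Phi\,du$ under $H$ differ from these measures by $O(\tau)$ in total variation.

Fix $\delta$, write $c=c_\delta$ and $v=v_\delta$, and put $\ell=h^{2/3}$. By periodicity,
$$S_\delta=\int_{\mathbb T}\pi(c(t))W_t\,dt,\qquad W_t=\int\phi(s)\,\pi\big(c(t)^{-1}c(t+\ell s)\big)\,ds .$$
For $|a|\le\ell$, $|s|\le1$ and $|u|\le3$, the Campbell--Hausdorff formula gives
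$$\exp(a)\,c(t)^{-1}c(t+\ell s)\exp(hu)=\exp\big(a+\ell sv(t)+hH(u)\big),$$
where $H$ depends on $a,s,t$ and $\|H-{\rm id}\|_{C^1}\lesssim\ell^2/h=h^{1/3}$.

Fix $z\in Z$. Let $F(a)=\pi(\exp a)z$ for $|a|\le C\ell$, with $C$ large, and let $F(a)=0$ otherwise. For $|a|\le\ell$, the preceding observations give
$$\pi(\exp a)W_t\Delta_hz=A^\phi_{\ell v(t)}(\zeta^{(h)}*F)(a)+O(h^{1/3}\|z\|).$$
The norm of the left side does not depend on $a$. Take the quadratic mean over $|a|\le\ell$, and integrate in $t$. Since $\|F\|_{L^2(\R^n;Z)}\lesssim\ell^{n/2}\|z\|$, Theorem \ref{thm:core} with $X=Z$ and $p=2$ yields
$$\|S_\delta\Delta_h\|\lesssim(h/\ell)^\sigma+h^{1/3}\lesssim h^{\epsilon}.$$
This is uniform in $\delta$, because \eqref{eq:ft} holds uniformly by compactness. Now $I-\Phi_h=\sum_{j\ge1}\Delta_{2^{-j}h}$ in the strong topology, and so
$$\|S_\delta(I-\Phi_h)\|\lesssim h^\epsilon .$$

Finally, $c_{\delta'}(t)^{-1}c_\delta(t)$ lies within distance $O(|\delta-\delta'|)$ of the identity. The same change of variables gives $\|(S_\delta-S_{\delta'})\Phi_h\|\lesssim|\delta-\delta'|/h$ when $|\delta-\delta'|/h$ is small. For small $|\delta-\delta'|$, take $h=|\delta-\delta'|^{1/2}$. In the remaining case the theorem is trivial.
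\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We may assume $|\delta|\le1/2$. Let $G={\rm SO}(3)$ act by right translations on $Z=L^p(G;X)$, which has nontrivial type. Let $u_t$ be the rotation about $e_3$ through the angle $2\pi t$, and let $k_\delta$ be the rotation about $e_2$ through the angle $\arccos\delta$. Put $c_\delta(t)=u_tk_\delta u_{-t}$. Under the usual identification of the Lie algebra with $\R^3$,
$$v_\delta(t)=2\pi\,u_t(k_\delta^{-1}e_3-e_3).$$
This describes a circle of radius $2\pi\sqrt{1-\delta^2}$ in a plane that does not contain the origin. Hence $v_\delta,v_\delta',v_\delta''$ span $\R^3$, and Theorem \ref{thm3} applies.

The map $f\mapsto F$, where $F(g)=f(ge_3)$, embeds $L^p(S^2;X)$ isometrically in $Z$ when the measures are normalized. Moreover,
$$\int_{\mathbb T}F(gc_\delta(t))\,dt=\int_{\mathbb T}f(gu_tk_\delta e_3)\,dt=\mathcal T_\delta f(ge_3).$$
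This proves \eqref{eq:laff}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bo1} J. Bourgain, \emph{A Hausdorff--Young inequality for B-convex Banach spaces}, Pacific J. Math. \textbf{101} (1982), 255--262.
\bibitem{Bo2} J. Bourgain, \emph{Vector-valued singular integrals and the $H^1$--BMO duality}, Probability theory and harmonic analysis (Cleveland, 1983), Dekker, 1986, 1--19.
\bibitem{CZ1} A. P. Calder\'on and A. Zygmund, \emph{On singular integrals}, Amer. J. Math. \textbf{78} (1956), 289--309.
\bibitem{CZ2} A. P. Calder\'on and A. Zygmund, \emph{Algebras of certain singular operators}, Amer. J. Math. \textbf{78} (1956), 310--320.
\bibitem{CR} M. Christ and J. L. Rubio de Francia, \emph{Weak type $(1,1)$ bounds for rough operators II}, Invent. Math. \textbf{93} (1988), 225--237.
\bibitem{CW} R. R. Coifman and G. Weiss, \emph{Transference methods in analysis}, CBMS Regional Conf. Ser. Math. 31, Amer. Math. Soc., 1977.
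\bibitem{DR} J. Duoandikoetxea and J. L. Rubio de Francia, \emph{Maximal and singular integral operators via Fourier transform estimates}, Invent. Math. \textbf{84} (1986), 541--561.
\bibitem{GW} M. Girardi and L. Weis, \emph{Operator-valued Fourier multiplier theorems on $L_p(X)$ and geometry of Banach spaces}, J. Funct. Anal. \textbf{204} (2003), 320--354.
\bibitem{HL} G. Hong and H. Liu, \emph{Vector-valued Hilbert transforms along curves}, Banach J. Math. Anal. \textbf{10} (2016), 430--450.
\bibitem{HLX} G. Hu, X. Lai and Q. Xue, \emph{On the composition of rough singular integral operators}, arXiv:1811.02878.
\bibitem{Hy} T. Hyt\"onen, \emph{Anisotropic Fourier multipliers and singular integrals for vector-valued functions}, Ann. Mat. Pura Appl. \textbf{186} (2007), 455--468.
\bibitem{HNVW} T. Hyt\"onen, J. van Neerven, M. Veraar and L. Weis, \emph{Analysis in Banach spaces}, Vols. I--III, Springer, 2016--2023.
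\bibitem{LS1} T. de Laat and M. de la Salle, \emph{Strong property (T) for higher-rank simple Lie groups}, Proc. Lond. Math. Soc. \textbf{111} (2015), 936--966.
\bibitem{LS2} T. de Laat and M. de la Salle, \emph{Actions of higher rank groups on uniformly convex Banach spaces}, preprint, 2023.
\bibitem{La1} V. Lafforgue, \emph{Un renforcement de la propri\'et\'e (T)}, Duke Math. J. \textbf{143} (2008), 559--602.
\bibitem{La2} V. Lafforgue, \emph{Propri\'et\'e (T) renforc\'ee banachique et transformation de Fourier rapide}, J. Topol. Anal. \textbf{1} (2009), 191--206.
\bibitem{Lai1} X. Lai, \emph{Vector-valued singular integral operators with rough kernels}, preprint.
\bibitem{Lai2} X. Lai, \emph{Weak $(1,1)$ estimate for maximal truncated rough singular integral operator}, arXiv:2508.17737.
\bibitem{Op} I. Oppenheim, \emph{Banach property (T) for ${\rm SL}_n(\Z)$ and its applications}, Invent. Math. \textbf{234} (2023), 893--930.
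\bibitem{PS} D. H. Phong and E. M. Stein, \emph{Some further classes of pseudo-differential and singular-integral operators arising in boundary-value problems I, Composition of operators}, Amer. J. Math. \textbf{104} (1982), 141--172.
\bibitem{Pi} G. Pisier, \emph{Complex interpolation between Hilbert, Banach and operator spaces}, Mem. Amer. Math. Soc. \textbf{208} (2010).
\bibitem{PrS} M. Pramanik and A. Seeger, \emph{$L^p$ regularity of averages over curves and bounds for associated maximal operators}, Amer. J. Math. \textbf{129} (2007), 61--103.
\bibitem{Ru} J. L. Rubio de Francia, \emph{Martingale and integral transforms of Banach space valued functions}, Lecture Notes in Math. 1221, Springer, 1986, 195--222.
\bibitem{RRT} J. L. Rubio de Francia, F. J. Ruiz and J. L. Torrea, \emph{Calder\'on--Zygmund theory for operator-valued kernels}, Adv. Math. \textbf{62} (1986), 7--48.
\bibitem{dS1} M. de la Salle, \emph{Towards strong Banach property (T) for ${\rm SL}(3,\R)$}, Israel J. Math. \textbf{211} (2016), 105--145.
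\bibitem{dS2} M. de la Salle, \emph{Strong property (T) for higher-rank lattices}, Acta Math. \textbf{223} (2019), 151--193.
\bibitem{Se} A. Seeger, \emph{Singular integral operators with rough convolution kernels}, J. Amer. Math. Soc. \textbf{9} (1996), 95--105.
\bibitem{SW} E. M. Stein and S. Wainger, \emph{Problems in harmonic analysis related to curvature}, Bull. Amer. Math. Soc. \textbf{84} (1978), 1239--1295.
\end{thebibliography}

\end{document}
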